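\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}

\title[Demailly's inequality on arithmetic surfaces]{Demailly's inequality on arithmetic surfaces and varieties of general type}
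\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Demailly's conjecture predicts that an algebraically hyperbolic projective variety is of general type. We prove an integral version of this prediction in every dimension. If Demailly's inequality holds, with constant $\alpha$, on the components of the special fibres of arithmetic surfaces mapping to a polarized variety $(X,L)$, then $\alpha K_Y-L$ is pseudo-effective on a resolution $Y$ of any subvariety of $X$. Moreover, a smooth projective variety is of general type if and only if such an inequality holds for arithmetic surfaces through a general $p$-adic point. Our hypothesis is a priori stronger than algebraic hyperbolicity, and the original prediction remains open.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about deducing positivity of the canonical class from a lower bound on the genus of curves. Let $k$ be an algebraically closed field of characteristic zero, let $X$ be a projective variety over $k$, and let $L$ be an ample line bundle on $X$. Following Demailly \cite{Dem97} and Javanpeykar--Kamenova \cite{JK}, one calls $X$ \emph{algebraically hyperbolic} if there are $\alpha,\beta>0$ such that
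\begin{equation}\label{eq:dem}
\deg f^*L\leq \alpha\,(2g(C)-2)+\beta
\end{equation}
for all morphisms $f\colon C\to X$ from smooth projective connected curves.

Demailly conjectured that, over $\mathbb C$, such a variety is Kobayashi hyperbolic. Several consequences of this conjecture, concerning automorphisms and spaces of maps, are established in \cite{JK}. Kobayashi hyperbolic projective manifolds were recently shown to have ample canonical bundle \cite{OAI1}; see also \cite{QT,Zhang}. The algebraic counterpart of that theorem is the following statement.

\begin{conjecture}[Demailly, Lang]\label{conj:main}
Every integral subvariety of an algebraically hyperbolic projective variety is of general type.
\end{conjecture}

Together with the Green--Griffiths conjecture, this implies Demailly's conjecture. Its difficulty is that one has to construct curves. On an $n$-dimensional manifold with trivial canonical class, curves of genus $g$ have expected dimension $(n-3)(1-g)$, which is negative for $n\geq4$ and $g\geq2$.

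\subsection{Integral hyperbolicity}
When a curve degenerates, its degree and its canonical degree are both sums of contributions from the components of the special fibre. We ask for \eqref{eq:dem} one component at a time. For a prime $p$, write $\FF=\overline{\FF}_p$, and let $W$ be its ring of Witt vectors.

\begin{definition}
Let $\cX$ be a projective $W$-scheme. A \emph{vertical curve} in $\cX$ is a triple $(S,C,f)$ with the following properties.
\begin{enumerate}
\item $S$ is a regular integral scheme, flat and projective of relative dimension one over $W$.
\item $C$ is a smooth irreducible component of the special fibre $S_0$, and every point of $C$ is a smooth point or a node of $S_0$.
\item $f\colon S\to\cX$ is a $W$-morphism which is non-constant on $C$.
\end{enumerate}
It is \emph{admissible} if the inseparable degree of $C\to f(C)$ is at most $p$.
\end{definition}

Let $K_S$ be the relative canonical class. If $C$ contains $b$ nodes of $S_0$, then
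\begin{equation}\label{eq:adj}
C^2=-b,\qquad K_S\cdot C=2g(C)-2+b.
\end{equation}

A \emph{model} of $(X,L)$ is a projective scheme $\cX$ with an ample line bundle $\cL$ over a finitely generated subring $R\subset k$, whose base change to $k$ is $(X,L)$. A \emph{place of $R$ at $p$} is a ring homomorphism $\sigma\colon R\to W$. We write $\cX_\sigma$ for the resulting $W$-scheme.

\begin{definition}\label{def:int}
We say that $(X,L)$ is \emph{integrally hyperbolic with constant $\alpha>0$} if there are a model and a number $\beta>0$ such that
\begin{equation}\label{eq:int}
\deg_C f^*\cL\leq\alpha\,K_S\cdot C+\beta
\end{equation}
for every place $\sigma$, at any prime, and every admissible vertical curve $(S,C,f)$ in $\cX_\sigma$.
\end{definition}

Two comparisons explain this definition. First, replace $W$ by $k[[t]]$ and $\cX_\sigma$ by the constant family. By \eqref{eq:adj}, the resulting condition is exactly algebraic hyperbolicity. Second, by Demailly--Lempert--Shiffman \cite{DLS}, a complex projective manifold is Kobayashi hyperbolic if and only if the pull-back of a K\"ahler form to every algebraic curve is bounded pointwise by a fixed multiple of the Poincar\'e form. Inequality \eqref{eq:int} is the analogue of this Schwarz lemma at the finite places.

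Integrally hyperbolic varieties are algebraically hyperbolic, and they include all smooth projective varieties with ample cotangent bundle (Section \ref{S2}).

\subsection{Integrally hyperbolic varieties are of general type}
Our main result proves the integral version of Conjecture \ref{conj:main}, in a form which is uniform over all subvarieties and retains the constant $\alpha$.

\begin{theorem}\label{thm:main}
Let $(X,L)$ be integrally hyperbolic with constant $\alpha$. Let $V\subset X$ be an integral closed subvariety of dimension $n\geq1$, and let $\pi\colon Y\to V$ be a projective resolution. Then $\alpha K_Y-\pi^*L$ is pseudo-effective. In particular, $V$ is of general type, and
\[
\vol(K_Y)\geq \alpha^{-n}\deg_L V .
\]
If $X$ is smooth, then $K_X$ is ample.
\end{theorem}

There is no restriction on the dimension, the singularities or the Picard number, and the proof does not use the abundance conjecture. In particular, no Calabi--Yau variety is integrally hyperbolic.

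\subsection{A characterization of varieties of general type}
For a smooth $W$-scheme $\cX$, let $J_r(\cX)$ be its Greenberg transform \cite{Gre}. This is a smooth $\FF$-scheme whose set of $\FF$-points is $\cX(W/p^{r+1})$. A vertical curve $(S,C,f)$ \emph{leaves} a closed subset $Z\subset J_r(\cX)$ if there is a point $c\in S(W)$, specializing to a point of $C$, such that $f(c)\bmod p^{r+1}$ is not in $Z$.

Let $X$ be smooth and connected. We call $(X,L)$ \emph{generically integrally hyperbolic} if there are a smooth model and $\alpha,\beta>0$ with the following property. For every place $\sigma$, there are $r\geq0$ and a proper closed subset $Z_\sigma\subset J_r(\cX_\sigma)$ such that \eqref{eq:int} holds for all admissible vertical curves which leave $Z_\sigma$.

\begin{theorem}\label{thm:iff}
A smooth projective connected variety of positive dimension over $k$ is of general type if and only if it is generically integrally hyperbolic.
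\end{theorem}

\subsection{Scope and related work}
We do not prove Conjecture \ref{conj:main} itself. The arithmetic surfaces that we construct violate \eqref{eq:int} on one component. We have no control over the other components, and hence none over the genus of the generic fibre.

The closest results to Theorem \ref{thm:main} are the complex-analytic theorems of \cite{OAI1,QT,Zhang}, which we do not use. Raising the degree of a curve by Frobenius, while keeping its genus, is Mori's idea \cite{Mori}. The resulting map need not lift to characteristic zero. Our main observation is that it does lift as a component of a reducible special fibre, and that the required number of nodes is governed by the maximal slope of the cotangent bundle along the curve. The prototype is the Deligne--Rapoport model of $X_0(p)$, one component of which maps to the $j$-line by Frobenius.

The new implication in Theorem \ref{thm:iff} is that hyperbolicity forces general type. The other implication applies Demailly's jet estimate \cite{Dem11}, in an algebraic form close to Cadorel's \cite{Cad}, to the arithmetic jet spaces studied by Buium \cite{Bui}. Estimates on such ``Witt jets'' appear in the announced work \cite{OAI2} on Vojta's conjecture, which we know through the account in \cite{GHX}. We claim no novelty for that method. We give a full proof of what we need, since it shows that the generic form of our hypothesis is also necessary.

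\subsection{Outline of paper}
Section \ref{S2} contains basic properties and examples. In Section \ref{S3} we construct vertical curves and deduce a lower bound for slopes of the cotangent bundle. In Section \ref{S4} we turn this bound into positivity of the canonical class. Section \ref{S5} treats varieties of general type. The two theorems above are proved in Section \ref{S6}, and Section \ref{S7} states what remains open.

\begin{con}
A variety is reduced, separated and of finite type. To \emph{enlarge} $R$ is to replace it by a bigger finitely generated subring of $k$. A place of the bigger ring restricts to a place of $R$. Projective bundles parametrize invertible quotients. For a vector bundle on a curve, $\mu_{\max}$ is the largest slope of a non-zero subbundle. Results stated over $\mathbb C$ are applied over $k$ by the Lefschetz principle.
\end{con}

\section{Integral hyperbolicity: first properties}\label{S2}

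Every finitely generated ring $R\subset k$ has a place at every sufficiently large prime. Indeed, a dense open subset of $\Spec R$ is smooth over $\mathbb Z$. It has an $\overline{\FF}_p$-point for almost all $p$, and this point lifts to $W$.

\begin{proposition}\label{prop:alg}
An integrally hyperbolic variety is algebraically hyperbolic.
\end{proposition}
\begin{proof}
We may assume $\beta\geq2\alpha$, which takes care of constant maps. Let $\Gamma\to X$ be a map of degree $d>0$ from a smooth projective connected curve. Enlarge $R$ so that $\Gamma$ has a smooth projective model mapping to $\cX$, and choose a place at a prime $p>d$. The reduced map is separable onto its image. We obtain an admissible vertical curve with $b=0$, and \eqref{eq:int} becomes \eqref{eq:dem}.
\end{proof}

\begin{proposition}\label{prop:ample}
If $X$ is smooth and $\Omega_X$ is ample, then $X$ is integrally hyperbolic.
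\end{proposition}
\begin{proof}
Choose $m\geq 1$ and a smooth model on which $\Sym^m\Omega_{\cX/R}\otimes\cL^{-1}$ is globally generated. Let $(S,C,f)$ be an admissible vertical curve in $\cX_\sigma$. Let $e$ be the order of vanishing along $C$ of the differential $f^*\Omega_{\cX_\sigma/W}\to\omega_{S/W}$.

We claim that $e\leq1$. Let $z$ be an \'etale coordinate on $S$ at the generic point of $C$, and put $\partial=d/dz$. The operators $\partial^{[N]}=\partial^N/N!$ preserve the local ring at this point. If $e\geq2$, then every function $a$ pulled back from $\cX_\sigma$ satisfies $\partial a\equiv0\pmod{p^2}$. Since $p\,\partial^{[p]}a=\partial^{[p-1]}\partial a$, its reduction $\bar a$ is killed by both $\partial$ and $\partial^{[p]}$. Thus $\bar a=y^p$ with $(\partial y)^p=\partial^{[p]}\bar a=0$, so $\bar a$ is a $p^2$-th power. This contradicts admissibility.

It follows that $f^*\Omega_{\cX_\sigma/W}|_C$ has a non-zero map to $\omega_{S/W}(-eC)|_C$. Its image is an invertible quotient of degree at most $K_S\cdot C+b\leq 2K_S\cdot C+2$. By global generation, $\deg_Cf^*\cL\leq m(2K_S\cdot C+2)$.
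\end{proof}

\section{Lifting inseparable curves}\label{S3}

We first show that any curve in the special fibre of a smooth projective $W$-scheme is realized by a vertical curve. The canonical degree needed for this depends only on the genus and on the negativity of the tangent bundle along the curve.

\begin{proposition}\label{prop:lift}
Let $\cX$ be smooth and projective over $W$, with special fibre $X_0$. Let $f_0\colon C\to X_0$ be a non-constant map from a smooth projective connected curve of genus $g$ over $\FF$. Let $a\geq1$ be an integer such that every invertible quotient of $f_0^*T_{X_0}$ has degree greater than $-a$. Then there is a vertical curve $(S,C,f)$ in $\cX$ with
\[
f|_C=f_0,\qquad K_S\cdot C=a+4g-2.
\]
Moreover, given $r\geq0$, a point $c_0\in C(\FF)$ and a lift $x\in\cX(W)$ of $f_0(c_0)$, we can arrange that $f(c)\equiv x\pmod{p^{r+1}}$ for some $c\in S(W)$ specializing to $c_0$.
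\end{proposition}
\begin{proof}
Since $\cX$ is smooth, data $r,c_0,x$ as in the last assertion exist, and we fix them.

\smallskip\noindent\emph{Step 1: a surface in which $C$ is negative.}
Put $b=a+2g$. Lift $C$ to a smooth projective curve $\cC$ over $W$, and lift $c_0$ to a section $c$. Let $D\subset\cC$ be a sum of $b$ pairwise disjoint sections, disjoint from $c$. Consider
\[
T=\Spec_{\cC}\bigoplus_{j\geq0}\OO(jD),\qquad B=\bigoplus_{j\geq0}H^0(\cC,\OO(jD)).
\]
As $D$ is relatively ample, $B$ is a finitely generated $W$-algebra and the natural map $T\to\Spec B$ is proper \cite[II, \S8.8]{EGA}. Let $s\in B_1$ be the section defining $D$, viewed as a function on $T$, and set
\[
\Sigma=\{s=p\}\subset T,\qquad A=B/(s-p).
\]
Then $\Sigma$ is proper over $A$.

Let $z$ be a local equation of $D$, and let $u$ be the corresponding fibre coordinate on $T$. Then $\Sigma$ has the equation $uz=p$. Near $D$, the function $z$ is an \'etale coordinate on $\cC$. Away from $D$, the scheme $\Sigma$ is $\cC\setminus D$, and so contains the section $c$. Hence $\Sigma$ is regular and flat over $W$, with reduced nodal special fibre.

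The ideal $I=(u)$ defines a copy of $C$ in $\Sigma$, which contains exactly $b$ nodes, and
\[
I^j/I^{j+1}=\OO_C(jD).
\]
The ideal $\mathfrak m=B_+A$ satisfies $A/\mathfrak m=\FF$. Since $b\geq2g$, the line bundle $\OO(D)$ is globally generated, so that $\mathfrak m\OO_\Sigma=I$.

\smallskip\noindent\emph{Step 2: a formal lift.}
Let $\Sigma_j\subset\Sigma$ be defined by $I^{j+1}$. Its inverse image under $c$ is $\Spec W/p^{j+1}$. We construct compatible $W$-morphisms $f_j\colon\Sigma_j\to\cX$ with $f_j(c)=x\bmod p^{j+1}$.

Suppose that $j\geq 1$ and that $f_{j-1}$ is given. Since $\cX$ is smooth, its local extensions to $\Sigma_j$ form a torsor under $f_0^*T_{X_0}\otimes\OO_C(jD)$. The value at $c$ of an extension differs from $x$ by an element of the fibre of this bundle at $c_0$. Hence the local extensions with the prescribed value form a torsor under $f_0^*T_{X_0}\otimes\OO_C(jD-c_0)$. The first cohomology group of this bundle is dual to
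\[
\Hom\bigl(f_0^*T_{X_0},\,\omega_C(c_0-jD)\bigr).
\]
The target has degree at most $2g-1-b=-a-1$, so this group is zero by the hypothesis on $a$. Thus $f_j$ exists.

\smallskip\noindent\emph{Step 3: algebraization.}
Let $\widehat A$ be the $\mathfrak m$-adic completion of $A$. Since $\Sigma$ is proper over $A$ and $\mathfrak m\OO_\Sigma=I$, the maps $f_j$ come from a morphism $\Sigma\otimes_A\widehat A\to\cX$, by Grothendieck's existence theorem \cite[III, 5.4.1]{EGA}.

The functor $A'\mapsto\Hom_W(\Sigma\otimes_AA',\cX)$ commutes with filtered colimits, and $A$ is of finite type over the excellent discrete valuation ring $W$. In this situation, Artin's theorem \cite[Theorem 1.12]{Art} says that an $\widehat A$-point of the functor is congruent, modulo any given power of $\mathfrak m$, to a point over the henselization at $\mathfrak m$. We obtain an \'etale $A$-algebra $A'$ with $A'/\mathfrak mA'=\FF$ and a morphism
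\[
f\colon\Sigma'=\Sigma\otimes_AA'\longrightarrow\cX
\]
which restricts to $f_r$ on $\Sigma_r\subset\Sigma'$. By Hensel's lemma, $c$ lifts to a section of $\Sigma'$ through $c_0$. It satisfies $f(c)\equiv x\pmod{p^{r+1}}$.

Replace $\Sigma'$ by its connected component containing $C$. It is regular and quasi-projective over $W$. Take a projective closure of the graph of $f$, and resolve its singularities without changing $\Sigma'$ \cite{Lip}. This gives $S$, with $\Sigma'$ as an open neighbourhood of $C$. By \eqref{eq:adj}, we have $K_S\cdot C=2g-2+b=a+4g-2$.
\end{proof}

Let $Y$ be a smooth projective connected variety over $k$. A \emph{covering family} on $Y$ is a smooth projective family of connected curves over an integral variety, together with a dominant map to $Y$ which is non-constant on the fibres. A map $h\colon\Gamma\to Y$ is \emph{movable} if it is a member of such a family. A big line bundle has positive degree on every movable curve.

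We now apply Proposition \ref{prop:lift} after composing with Frobenius. As $p$ grows, the genus becomes negligible and only the slope remains.

\begin{theorem}\label{thm:slope}
Let $\pi\colon Y\to X$ be a morphism from a smooth projective connected variety. Let $h\colon\Gamma\to Y$ be a map from a smooth projective connected curve with $d=\deg h^*\pi^*L>0$. Assume one of the following.
\begin{enumerate}
\item $(X,L)$ is integrally hyperbolic with constant $\alpha$.
\item $(X,L)$ is generically integrally hyperbolic with constant $\alpha$, the map $\pi$ is the identity, and $h$ is movable.
\end{enumerate}
Then $d\leq\alpha\,\mu_{\max}(h^*\Omega_Y)$.
\end{theorem}
\begin{proof}
Let $\lambda>0$ be a rational number with $\mu_{\max}(h^*\Omega_Y)<\lambda d$. It is enough to show that $\alpha\lambda\geq1$. Let $g$ be the genus of $\Gamma$, and let $\xi$ be the tautological class on $\PP(h^*T_Y)$. Every quotient bundle of $h^*T_Y$ has slope greater than $-\lambda d$. As $k$ has characteristic zero, the $\QQ$-divisor $\xi+\lambda L$ is therefore ample on $\PP(h^*T_Y)$ \cite[\S6.4]{Laz}. (We omit pull-backs from the notation.)

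Assume (1). Enlarge $R$ so that $Y$ and $\Gamma$ have smooth projective models, the maps $\pi$ and $h$ extend, and $\xi+\lambda\cL$ is relatively ample. For a large prime $p>d$, choose a place $\sigma$ at $p$, and let $h_0\colon\Gamma_0\to Y_0$ be the reduction of $h$. Let $C\to\Gamma_0$ be the purely inseparable cover of degree $p$ by a smooth projective curve. Then $C$ has genus $g$. Write $f_0\colon C\to Y_0$ for the composition.

An invertible quotient $Q$ of $f_0^*T_{Y_0}$ defines a non-constant map $C\to\PP(h_0^*T_{Y_0})$. By ampleness, $\deg Q+\lambda pd>0$. Hence Proposition \ref{prop:lift} applies to the model of $Y$, with $a=\lceil\lambda pd\rceil$. Composing with $\pi$, we get a vertical curve of degree $pd$ in $\cX_\sigma$. It is admissible, because $\Gamma_0\to X_0$ has degree $d<p$ with respect to $\cL$ and is thus separable onto its image. Now \eqref{eq:int} gives
\begin{equation}\label{eq:limit}
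pd\leq\alpha\,(\lambda pd+4g-1)+\beta.
\end{equation}
The numbers $d,g,\lambda,\alpha,\beta$ do not depend on $p$. Letting $p\to\infty$, we obtain $\alpha\lambda\geq1$.

Assume (2), and take a covering family containing $h$. Since ampleness is an open condition, we may shrink its base so that $\xi+\lambda L$ is relatively ample. The image of the family still contains a dense open subset $U\subset X$. Enlarge $R$ so that the family extends, relative ampleness persists, and $U$ extends to an open subset $\cU\subset\cX$ which has non-empty fibres and lies in the image of the family.

Let $\sigma$ be a place at a large prime $p>d$, with exceptional set $Z_\sigma\subset J_r(\cX_\sigma)$. The scheme $J_r(\cX_\sigma)$ is Zariski-locally the product of $X_0$ with an affine space, so it is irreducible. Hence there is a point $x\in\cX_\sigma(W)$ whose reduction modulo $p$ lies in $\cU$ and whose reduction modulo $p^{r+1}$ is not in $Z_\sigma$. Choose a member $h_0\colon\Gamma_0\to X_0$ of the reduced family through $x\bmod p$, and repeat the construction above. By the last assertion of Proposition \ref{prop:lift}, the vertical curve can be chosen to leave $Z_\sigma$. Thus \eqref{eq:limit} holds again.
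\end{proof}

\section{From slopes to positivity of the canonical class}\label{S4}

This section takes place in characteristic zero. We use the following known results.

\begin{enumerate}
\item[(a)] A smooth projective variety is uniruled if and only if its canonical class is not pseudo-effective \cite{BDPP}.
\item[(b)] A projective klt pair $(Y,\Delta)$ with $K_Y+\Delta$ big has a log canonical model \cite{BCHM}.
\item[(c)] Let $Z$ be a normal projective variety of dimension $n\geq2$ which is not uniruled, and let $A$ be ample on $Z$. For $m$ large and divisible, $\Omega_Z$ is nef on a general complete intersection of $n-1$ members of $|mA|$ \cite{Miy}.
\item[(d)] If, in (c), $Z$ has canonical singularities and $A=K_Z$, then this restriction of $\Omega_Z$ is semistable. This combines the semistability of the tangent sheaf \cite{Eno,Gue} with the restriction theorem \cite{Fle}.
\item[(e)] If $A$ and $B$ are nef $\QQ$-divisors on a projective $n$-fold and $A^n>nA^{n-1}\cdot B$, then $A-B$ is big (Siu; see \cite[Theorem 2.2.15]{Laz}).
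\end{enumerate}

\begin{proposition}\label{prop:big}
Let $Y$ be a smooth projective connected variety of dimension $n\geq1$, let $L$ be a big semiample line bundle on $Y$, and let $\alpha>0$. Suppose that
\begin{equation}\label{eq:slope}
\deg h^*L\leq\alpha\,\mu_{\max}(h^*\Omega_Y)
\end{equation}
for every movable $h\colon\Gamma\to Y$. Then $\alpha K_Y-L$ is pseudo-effective.
\end{proposition}
\begin{proof}
For $n=1$, take $h$ to be the identity. Assume $n\geq2$. A uniruled variety carries a movable free rational curve, on which the left side of \eqref{eq:slope} is positive and the right side is not. Hence $Y$ is not uniruled, and $K_Y$ is pseudo-effective by (a).

Let $t\geq0$ be a rational number such that $K_Y+tL$ is big. Every $t>0$ has this property. Since $L$ is semiample, there is a klt pair $(Y,\Delta)$ with $\Delta\sim_\QQ tL$. Let $Y\dashrightarrow Z$ be its log canonical model, and let $A$ be the ample $\QQ$-divisor on $Z$ induced by $K_Y+tL$. On a common resolution, with maps $u$ to $Y$ and $v$ to $Z$, we have
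\[
u^*(K_Y+tL)\sim_\QQ v^*A+E,
\]
where $E$ is effective and $v$-exceptional.

The map $Z\dashrightarrow Y$ contracts no divisor. Hence it is an open immersion outside a subset of codimension at least two. A general complete intersection curve $\Gamma$ as in (c) avoids this subset, and also avoids $v(E)$. It is therefore a movable curve on $Y$, with $\Omega_Y|_\Gamma=\Omega_Z|_\Gamma$ and
\[
(K_Y+tL)\cdot\Gamma=m^{n-1}A^n,\qquad L\cdot\Gamma=m^{n-1}(v^*A)^{n-1}\cdot u^*L .
\]
Applying (e) to $v^*A$ and $s\,u^*L$, we find that, for rational $s$,
\begin{equation}\label{eq:siu}
K_Y+(t-s)L\ \text{ is big whenever }\ 0\leq s<\frac{(K_Y+tL)\cdot\Gamma}{n\,L\cdot\Gamma}.
\end{equation}

First take $0<t<1/(n\alpha)$. By (c), the bundle $\Omega_Y|_\Gamma$ is nef, so its maximal slope is at most its degree $K_Y\cdot\Gamma$. By \eqref{eq:slope}, we get $K_Y\cdot\Gamma\geq L\cdot\Gamma/\alpha$. Thus $s=t$ is allowed in \eqref{eq:siu}, and $K_Y$ is big.

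We may now take $t=0$, so that $Z$ is the canonical model of $Y$. By (d), the maximal slope of $\Omega_Y|_\Gamma$ equals $K_Y\cdot\Gamma/n$. By \eqref{eq:slope}, the upper bound in \eqref{eq:siu} is at least $1/\alpha$. Hence $K_Y-sL$ is big for all rational $0\leq s<1/\alpha$, which proves the proposition.
\end{proof}

\section{Vertical curves on varieties of general type}\label{S5}

We construct negatively twisted functions on Greenberg transforms and bound their poles along a vertical curve. Both steps must be uniform in $p$.

For a smooth $W$-scheme $\cX$ and an $\FF$-algebra $A$, one has $J_r(\cX)(A)=\cX(W_{r+1}(A))$. A function $a$ on $\cX$ thus gives a Witt vector $(a_0,\dots,a_r)$ of functions on $J_r(\cX)$. If an affine open $\cU\subset \cX$ has \'etale coordinates $x_1,\dots,x_n$, then $J_r(\cU)=U_0\times\mathbb A^{nr}$. The fibre coordinates are the Witt components $x_{i,j}$ of the $x_i$, for $1\leq j\leq r$.

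\begin{lemma}\label{lem:witt}
Let $A$ be an $\FF$-algebra with subspaces $A_0\subset A_1\subset\cdots$ such that $1\in A_0$ and $A_vA_w\subset A_{v+w}$. Let $W^\flat\subset W_{r+1}(A)$ consist of the vectors with $a_j\in A_{jp^j}$ for all $j$.
\begin{enumerate}
\item $W^\flat$ is a $W$-subalgebra, and $W^\flat\to A_0$ is surjective with nilpotent kernel.
\item Let $B'\to B$ be an \'etale map of $W$-algebras, and let $\phi\colon B\to W_{r+1}(A)$ be a $W$-algebra homomorphism. If $\phi(B')\subset W^\flat$ and $\phi(y)_0\in A_0$ for all $y\in B$, then $\phi(B)\subset W^\flat$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $j$-th component of a sum of Witt vectors is an isobaric polynomial of weight $p^j$, where the components of index $i\leq j$ have weight $p^i$. So $W^\flat$ is closed under addition. Closure under multiplication, and the nilpotence, follow from
\[
V^i[a]\cdot V^j[b]=V^{i+j}[a^{p^j}b^{p^i}].
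\]
Since $W^\flat$ contains $W_{r+1}(\FF)$, this proves (1). For (2), \'etaleness lifts $B\to A_0$ to a $B'$-homomorphism $B\to W^\flat$. It equals $\phi$, by uniqueness of lifts along $W_{r+1}(A)\to A$.
\end{proof}

Give $x_{i,j}$ the weight $jp^j$, and filter $\OO(J_r(\cU))$ by weight. By Lemma \ref{lem:witt}, for every function $a$ on $\cU$ the component $a_j$ has weight at most $jp^j$. Hence the polynomials of weight at most $m$ form a vector bundle $E_{r,m}$ on $X_0$, independent of the coordinates. For the same reason, pull-back along a map of smooth $W$-schemes does not increase weights.

For $j\geq1$, Taylor's formula along the square-zero ideal $V^jA\subset W_{j+1}(A)$ gives
\[
a_j=\sum_i\Bigl(\frac{\partial a}{\partial x_i}\Bigr)^{p^j}x_{i,j}+\bigl(\text{a polynomial in the $x_{i,j'}$ with $j'<j$}\bigr).
\]
Let $l_j$ be the degree of a monomial in the variables of index $j$, and order the tuples $(l_r,\dots,l_1)$ lexicographically. This defines a filtration of $E_{r,m}$ with graded pieces
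\begin{equation}\label{eq:graded}
\bigotimes_{j=1}^r\Sym^{l_j}\bigl((F^j)^*\Omega_{X_0}\bigr),\qquad\sum_j jp^jl_j\leq m,
\end{equation}
where $F$ is the absolute Frobenius.

\begin{lemma}\label{lem:poles}
Let $\cX$ be smooth and projective over $W$. Let $P\in H^0(X_0,E_{r,m}\otimes\cL^{-t})$, with zero locus $Z\subset J_r(\cX)$. Every vertical curve $(S,C,f)$ which leaves $Z$ satisfies
\[
t\deg_Cf^*\cL\leq m\,(K_S\cdot C+2).
\]
\end{lemma}
\begin{proof}
Remove from $S$ the components of $S_0$ other than $C$. The result $S^\circ$ is smooth over $W$, and its special fibre $C^\circ$ is the complement in $C$ of the $b$ nodes. As $S$ is regular, a section specializing to $C$ lies in $S^\circ$. Hence the pull-back of $P$ to $J_r(S^\circ)$ is non-zero. It has weight at most $m$. By \eqref{eq:graded} applied to $S^\circ$, its leading term is a non-zero section over $C^\circ$ of $\omega_C^N\otimes f^*\cL^{-t}$, where $0\leq N=\sum p^jl_j\leq m$.

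We claim that this section has a pole of order at most $m$ at each node. A small affine neighbourhood $\Spec B$ of the node is \'etale over $B'=W[u,z]/(uz-p)$, with $C$ given by $u=0$. We may assume that it maps to a coordinate chart of $\cX$ on which $\cL$ is trivial. Write $(z_0,\dots,z_r)$ for the Witt vector of $z$. Then $z_0$ is a uniformizer on $C$, and $J_r(\Spec B[1/z])$ has coordinate ring
\[
A=(B/u)[z_0^{-1},z_1,\dots,z_r].
\]
Put $A_w=z_0^{-w}(B/u)[z_1,\dots,z_r]$. Clearly $z\in W^\flat$. Moreover $z=[z_0](1+\nu)$, where
\[
\nu=(0,\,z_1z_0^{-p},\dots,z_rz_0^{-p^r})
\]
is a nilpotent element of $W^\flat$. Therefore
\[
u=p/z=V[z_0^{-p}]\cdot(1+\nu)^{-1}\in W^\flat.
\]
By Lemma \ref{lem:witt}, all of $B$ maps to $W^\flat$. So the pull-back of $x_{i,j}$ has a pole of order at most $jp^j$ along $z_0=0$, and the claim follows.

Taking degrees, we get $t\deg_Cf^*\cL\leq N(2g(C)-2)+mb\leq m(2g(C)+b)$.
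\end{proof}

\begin{proposition}\label{prop:sections}
Let $X$ be smooth, projective and connected, of general type and of dimension $n\geq1$. There are a smooth model, an integer $r$ and a number $\gamma>0$ such that, for every place $\sigma$, we have $H^0(X_0,E_{r,m}\otimes\cL^{-t})\neq0$ for some $m\geq1$ and some $t\geq\gamma m$.
\end{proposition}
\begin{proof}
Resolving a rational section of the flag bundle of $\Omega_X$, we find a birational morphism $\pi\colon Y\to X$, with $Y$ smooth and projective, such that $\pi^*\Omega_X$ has a filtration with invertible quotients $M_1,\dots,M_n$. Their sum $\pi^*K_X$ is big. Hence there are an integer $q\geq1$, an ample divisor $A$ and an effective divisor $D$ with
\[
q(M_1+\dots+M_n)\sim A+\pi^*L+D.
\]
Choose a rational $\eta>0$ such that $A+\sum\epsilon_iM_i$ is ample, with top self-intersection at least $A^n/2$, whenever $\max|\epsilon_i|\leq\eta$. Choose $R$ so that these data extend and keep these properties on all geometric fibres $Y_0$. (Ampleness need only be imposed at the vertices of the cube.)

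After enlarging $R$, there is a constant $\kappa$ such that, on all geometric fibres,
\begin{equation}\label{eq:h1}
h^1\Bigl(Y_0,\,tA+\sum n_iM_i\Bigr)\leq\kappa\Bigl(1+|t|+\sum|n_i|\Bigr)^n .
\end{equation}
Indeed, write $A$ and the $M_i$ as differences of smooth very ample divisors, and spread these out. Adding or subtracting one of them changes the total dimension of the cohomology by at most that of a line bundle on the divisor. The bound follows by induction on the dimension.

Let $(y_{i,j})$ be a uniformly distributed point of the simplex $\{y_{i,j}\geq0,\ \sum y_{i,j}\leq1\}\subset\mathbb R^{nr}$. Put
\[
H_r=\sum_{j=1}^r\frac1j,\qquad\tau=\frac{H_r}{nr+1},\qquad\zeta_i=\sum_{j=1}^r\frac{y_{i,j}}j,\qquad\epsilon_i=q\Bigl(\frac{\zeta_i}\tau-1\Bigr).
\]
We claim that all even moments of $\epsilon_i$ of positive order tend to zero as $r\to\infty$. We can write $y_{i,j}=e_{i,j}/G$, where $G$ is the sum of $nr+1$ independent standard exponential variables, among them the $e_{i,j}$. The variable $G$ is independent of $(y_{i,j})$. Thus
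\[
\mathbb E(\zeta_i^d)=\frac{\mathbb E\bigl((\sum_je_{i,j}/j)^d\bigr)}{(nr+1)\cdots(nr+d)}.
\]
The sum $\sum_je_{i,j}/j$ has mean $H_r\to\infty$, and each of its higher cumulants is bounded in $r$. Hence $\mathbb E((\zeta_i/\tau)^d)\to1$ for every $d$, which proves the claim. We may therefore fix $r$, independently of the place, such that the function
\[
\Phi(\epsilon)=\begin{cases}A^n/(2\,n!)&\text{if }\max|\epsilon_i|<\eta,\\[2pt]-\kappa\,(2+\sum|\epsilon_i|)^n&\text{otherwise}\end{cases}
\]
has positive expectation.

Now fix a place at a prime $p$. Let $m\to\infty$, and put $t=\lfloor\tau m/q\rfloor$. By \eqref{eq:graded}, the bundle $\mathcal F=\pi^*(E_{r,m}\otimes\cL^{-t})(-tD)$ on $Y_0$ has a filtration whose quotients are the line bundles
\[
tA+\sum_i(N_i-qt)M_i,\qquad N_i=\sum_jp^jl_{i,j}.
\]
They are indexed by the tuples of integers $l_{i,j}\geq0$ with $\sum jp^jl_{i,j}\leq m$. The points $(jp^jl_{i,j}/m)$ equidistribute in the simplex. So the vectors $\epsilon(l)=((N_i-qt)/t)_i$ stay bounded and converge in distribution to $(\epsilon_i)$.

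Uniformly in $l$, the corresponding quotient satisfies
\[
h^0-h^1\geq t^n\bigl(\Phi(\epsilon(l))-o(1)\bigr).
\]
Inside the cube this follows from Fujita vanishing \cite[Theorem 1.4.35]{Laz}, which holds in every characteristic, and from Riemann--Roch. Outside the cube it follows from \eqref{eq:h1}. Since $\Phi$ is lower semicontinuous and has positive expectation, the sum of $h^0-h^1$ over all quotients is positive for large $m$.

By the long exact sequence, $h^0-h^1$ is superadditive in short exact sequences. Hence $h^0(\mathcal F)>0$. As $D$ is effective and $\pi_*\OO_{Y_0}=\OO_{X_0}$, the bundle $E_{r,m}\otimes\cL^{-t}$ has a non-zero section. We may take $\gamma=\tau/(2q)$.
\end{proof}

\section{Proofs of main results}\label{S6}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The line bundle $\pi^*L$ on $Y$ is big and semiample. By Theorem \ref{thm:slope}(1), it satisfies \eqref{eq:slope} on every movable curve. By Proposition \ref{prop:big}, the class $\alpha K_Y-\pi^*L$ is pseudo-effective. Hence $K_Y$ is big, and $\alpha^n\vol(K_Y)\geq\vol(\pi^*L)=\deg_LV$.

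Now let $X$ be smooth. We may assume that it is connected. Since $K_X$ is big, we can write $K_X\sim_\QQ A+E$ with $A$ ample and $E$ effective. For small rational $\epsilon>0$, the pair $(X,\epsilon E)$ is klt. By Proposition \ref{prop:alg}, the variety $X$ is algebraically hyperbolic and so has no rational curves. The cone theorem then shows that $K_X+\epsilon E$ is nef. Thus $(1+\epsilon)K_X\sim_\QQ(K_X+\epsilon E)+\epsilon A$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
If $X$ is generically integrally hyperbolic with constant $\alpha$, then Theorem \ref{thm:slope}(2) and Proposition \ref{prop:big} show that $\alpha K_X-L$ is pseudo-effective. So $X$ is of general type.

Conversely, let $X$ be of general type. For each place $\sigma$, let $Z_\sigma$ be the zero locus of a non-zero section given by Proposition \ref{prop:sections}. By Lemma \ref{lem:poles}, every vertical curve which leaves $Z_\sigma$, admissible or not, satisfies \eqref{eq:int} with $\alpha=1/\gamma$ and $\beta=2/\gamma$.
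\end{proof}

\section{A conjecture related to Demailly's conjecture}\label{S7}

We expect that imposing Demailly's inequality on each component does not change the class of varieties which satisfy it.

\begin{conjecture}\label{conj:final}
For a projective variety $X$ over $k$, the following are equivalent.
\begin{enumerate}
\item $X$ is algebraically hyperbolic.
\item $X$ is integrally hyperbolic.
\item Every integral subvariety of $X$ is of general type.
\end{enumerate}
\end{conjecture}

The implication $(2)\Rightarrow(1)$ is Proposition \ref{prop:alg}, and $(2)\Rightarrow(3)$ is Theorem \ref{thm:main}. Theorem \ref{thm:iff} gives a generic form of $(3)\Rightarrow(2)$, and Proposition \ref{prop:ample} gives the full implication when the cotangent bundle is ample. By Theorem \ref{thm:main}, the implication $(1)\Rightarrow(2)$, which is a statement about curves alone, would prove Conjecture \ref{conj:main}.

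\end{document}
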